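\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{problem}{Problem}
\newtheorem*{convention}{Convention}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\sPre}{\mathsf{sPre}}
\newcommand{\Mod}{\mathcal{M}\mathsf{od}}
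\newcommand{\Add}{\mathcal{A}\mathsf{dd}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Keq}{K\text{-}\mathrm{eq}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Del}{\mathbf{\Delta}}
\newcommand{\from}{\colon}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Rings model $K(\ZZ)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{algebraic $K$-theory, localization, delocalization, realization problem}
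\subjclass{19D50, 19D35, 18N55, 18N60, 16E20}

\begin{abstract}
The nonconnective $K$-theory of a ring is a module over $K(\ZZ)$, pointed by the class of the ring. We show that $K$-theory identifies the localization of the ordinary category of rings at the $K$-equivalences with the $\infty$-category of pointed $K(\ZZ)$-modules. As an application, we solve the realization problem for the $K$-theory of rings. A spectrum is the $K$-theory of a ring if and only if it admits a $K(\ZZ)$-module structure, and every $\ZZ$-indexed sequence of abelian groups is the sequence of $K$-groups of a simple ring.
\end{abstract}

\maketitle

\section*{Introduction}

\textbf{Algebraic $K$-theory} attaches to a ring $R$ a spectrum $K(R)$, whose homotopy groups $K_n(R)$, $n\in\ZZ$, are the $K$-groups of Grothendieck, Bass, Milnor and Quillen. The construction has been extended from rings to many kinds of categories, and for each kind of input one can ask which spectra come out.

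For categories the answer is ``all of them''. Thomason \cite{Tho95} proved that every connective spectrum is the $K$-theory of a symmetric monoidal category, and that inverting the $K$-equivalences between such categories recovers the homotopy category of connective spectra. Ramzi--Sosnilo--Winges \cite{RSW24} proved that every spectrum is the $K$-theory of a stable $\infty$-category. They later showed that the whole $\infty$-category of localizing motives is a localization of the $\infty$-category of small idempotent complete stable $\infty$-categories \cite{RSW25}.

For rings, the original input of the theory, there is an obstruction: $K(R)$ is always a module over $K(\ZZ)$. By Mitchell's theorem \cite{Mit90}, this rules out the sphere spectrum, for example. The \textbf{realization problem} asks whether there is any other obstruction. It cannot be solved at the level of motives. Indeed, the topological Hochschild homology of a ring is connective, so the desuspension of the motive of $\ZZ$ is not the motive of any ring.

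In this paper we determine the homotopy theory of rings as seen by $K$-theory. For a commutative ring $k$, let $\Alg_k$ be the ordinary category of associative unital $k$-algebras, and let $\Cat_k$ be the ordinary category of small $k$-linear categories. A map in either category is a \textbf{$K$-equivalence} if it induces an isomorphism on $K_n$ for all $n\in\ZZ$.

\begin{introthm}[Theorem \ref{thm:main}]\label{thm:A}
Let $k$ be a regular noetherian commutative ring, such as $\ZZ$ or a field. Then $K$-theory induces equivalences of $\infty$-categories
\[
\Cat_k[\Keq^{-1}]\xrightarrow{\sim}\Mod_{K(k)}
\qquad\text{and}\qquad
\Alg_k[\Keq^{-1}]\xrightarrow{\sim}(\Mod_{K(k)})_{K(k)/}.
\]
\end{introthm}

As an application, we solve the realization problem.

\begin{introthm}[Theorem \ref{thm:real} and Corollary \ref{cor:real}]\label{thm:B}
A spectrum is the $K$-theory of a ring if and only if it admits a $K(\ZZ)$-module structure. Moreover, for every field $k$ and every sequence $(A_n)_{n\in\ZZ}$ of abelian groups, there is a purely infinite simple $k$-algebra $R$ with $K_n(R)\cong A_n$ for all $n\in\ZZ$.
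\end{introthm}

The difficulty in Theorem \ref{thm:A} is that the usual tools for computing a localization are not at hand. The $K$-theory of rings is neither homotopy invariant nor excisive, and the interval that we will use has no projection to the point (Remark \ref{rem:noproj}). We proceed instead by \textit{delocalization}. To a simplicial presheaf on finitely presented linear categories we attach, functorially, one ordinary linear category, assembled from categories of elements. This identifies $\Cat_k[\Keq^{-1}]$ with a presentable $\infty$-category. Once all colimits are available, a Morita-type argument recognizes it as a category of modules.

\subsection*{Relation with other works}
The strategy is taken from Arakawa--Carmona--Pratali \cite{ACP25}. They prove that relative operads model $\infty$-operads by using a functorial resolution by a category of elements, Pratali's root functor \cite{Pra25}, as a homotopy inverse at the level of relative categories. Their argument in turn extends Joyal's delocalization theorem \cite{Ste17} and the theorem of Barwick--Kan \cite{BK12}. We use the resolution in the form given by Dugger \cite{Dug01}. The new points are a geometric realization that stays inside ordinary linear categories and computes colimits in $K$-theory, and a proof that the resulting $\infty$-category is stable.

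The closest earlier results are those of \cite{RSW24,RSW25}, which produce stable $\infty$-categories and not ordinary rings. For rings and additive categories, Karoubi and Wagoner \cite{Kar70,Wag72} realized the suspension of $K(R)$, and Pedersen--Weibel \cite{PW89} realized, up to a shift, the homology of finite complexes with coefficients in $K(R)$. Ara--Goodearl--Pardo \cite{AGP02} realized every countable abelian group as $K_0$ of a purely infinite simple ring. Corti\~nas--Thom \cite{CT07} and Garkusha \cite{Gar07} built triangulated categories out of rings, but for theories that are homotopy invariant and excisive. We borrow Karoubi's cone and filtrations, Gersten's use of free rings to produce loops \cite{Ger71,Ger74}, and the corepresentability argument of \cite{BGT13}. We do not know of a printed conjecture predicting Theorem \ref{thm:B}. To our knowledge, the problem was open even for general Eilenberg--Mac Lane spectra.

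\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the facts on $K$-theory and linear categories that we need. In Section \ref{sec:main}, we construct the geometric realization, prove the delocalization theorem, and deduce Theorem \ref{thm:A}. In Section \ref{sec:appl}, we prove Theorem \ref{thm:B} and record some consequences.

\begin{convention}
Localizations are taken in the sense of $\infty$-categories, in a larger universe when necessary. Colimits in $\Cat_k$ and tensor products over $k$ are the ordinary, underived ones. Rings are associative and unital unless stated otherwise, and $K$-theory is nonconnective. The base $k$ is an arbitrary commutative ring until regularity is explicitly assumed.
\end{convention}

\section{Preliminaries}\label{sec:prelim}

In this section, we fix notation, introduce a class of embeddings along which $K$-theory preserves pushouts, and compare linear categories with rings.

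\subsection{Linear categories and their $K$-theory}

A \textbf{linear category} is a small category enriched in $k$-modules. It need not have direct sums, and we regard an algebra as a linear category with one object. The category $\Cat_k$ is locally finitely presentable \cite{KL01} and closed symmetric monoidal under $\otimes=\otimes_k$.

We write $\widehat A$ for the completion of $A$ under finite direct sums and retracts. A functor $A\to B$ is a \textbf{Morita equivalence} if $\widehat A\to\widehat B$ is an equivalence. We write $\Perf(A)$ for the stable $\infty$-category of perfect complexes of $A$-modules and set $K(A)=K(\Perf(A))$. Since $K$-theory is lax symmetric monoidal \cite{BGT14}, we obtain a functor
\[
K\from\Cat_k\to\Mod_{K(k)}.
\]
We use the following known facts.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $K$ inverts Morita equivalences and preserves coproducts and filtered colimits. For functors $f,g\from A\to\widehat B$, we have $K(f\oplus g)\simeq K(f)+K(g)$.
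\item\label{K2} $K$ carries a sequence of stable $\infty$-categories that is a Verdier sequence up to idempotent completion to a cofiber sequence. For \ref{K1} and \ref{K2}, see \cite[\S9]{BGT13}.
\item\label{K3} $\Omega^\infty K(A)$ is naturally the group completion of the symmetric monoidal groupoid $(\widehat A^{\simeq},\oplus)$ \cite[IV.4, IV.7, V.2]{Wei13}.
\item\label{K4} Let $R_1\to R_{12}\leftarrow R_2$ be ring maps, one of which is surjective, and let $R$ be their pullback. Then the fiber of $K(R)\to K(R_1)\times_{K(R_{12})}K(R_2)$ is connective \cite[XII.8.3]{Bas68}, \cite[\S2]{LT19}.
\item\label{K5} If $k$ is regular noetherian, then $K(k)$ is connective, and for every set $X$ the map from $k$ to the free algebra $k\langle X\rangle$ is a $K$-equivalence \cite{Bas68,Ger74}.
\end{enumerate}
Gersten states the last assertion for nonnegative degrees. Negative degrees follow by applying it to $k[t_1^{\pm1},\dots,t_n^{\pm1}]$, because $K_{-n}(R)$ is a natural retract of $K_0(R[t_1^{\pm1},\dots,t_n^{\pm1}])$.

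\subsection{Karoubi embeddings}

A \textbf{full embedding} is a fully faithful linear functor $A\to U$ that is injective on objects. In this case we let $\langle A\rangle$ be the ideal of $U$ consisting of finite sums of morphisms that factor through objects of $A$. We let $U/A$ be the quotient of $U$ by this ideal; it has the same objects as $U$. The following is a one-sided variant of Karoubi's filtrations \cite{Kar70}.

\begin{defn}
A full embedding $A\to U$ is a \textbf{Karoubi embedding} if for every $f\from a\to u$ with $a\in A$, there is an $e\in\langle A\rangle(u,u)$ with $ef=f$.
\end{defn}

\begin{rem}\label{rem:finite}
Finitely many maps $f_i\from a_i\to u$ can then be fixed by a single $e$. Indeed, if $e$ fixes $f_1,\dots,f_{n-1}$ and $e'$ fixes $f_n-ef_n$, then $e+e'-e'e$ fixes $f_1,\dots,f_n$.
\end{rem}

\begin{prop}\label{prop:kar}\leavevmode
\begin{enumerate}
\item Karoubi embeddings are closed under composition.
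\item Let $j\from A\to U$ be a Karoubi embedding, let $f\from A\to B$ be any functor, and let $P=U\amalg_AB$. Then $B\to P$ is a Karoubi embedding, and $U/A\to P/B$ is a Morita equivalence.
\item If $A\to U$ and $A'\to U'$ are Karoubi embeddings, then so is
\[
(U\otimes A')\amalg_{A\otimes A'}(A\otimes U')\to U\otimes U'.
\]
In particular, taking $A'=\emptyset$, Karoubi embeddings are stable under tensoring with any linear category.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $A\to U\to T$ be Karoubi embeddings, and let $f\from a\to t$ with $a\in A$. Choose $\sum p_iq_i$ fixing $f$, where $q_i\from t\to u_i$ and $p_i\from u_i\to t$ with $u_i\in U$. Choose $e_i\in\langle A\rangle(u_i,u_i)$ fixing $q_if$. Then $\sum p_ie_iq_i$ lies in $\langle A\rangle$ and fixes $f$.

(2) At first we only use that $j$ is a full embedding. The objects of $P$ are those of $B$ together with those of $U$ not in $A$. The category of covariant $P$-modules is equivalent to the category of triples $(M,N,j^*M\cong f^*N)$, where $M$ is a $U$-module and $N$ is a $B$-module. Left Kan extension along $j$ satisfies $j^*j_!\cong\id$. Hence evaluation at $b\in B$ is corepresented by the pair $(j_!f^*B(b,-),\,B(b,-))$. By the Yoneda lemma,
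\begin{equation}\label{eq:pushout}
P(b,b')\cong B(b,b'),\qquad P(b,u)\cong U(j-,u)\otimes_AB(b,f-)
\end{equation}
for $b,b'\in B$ and $u\in U$. Thus $B\to P$ is a full embedding, and every map $b\to u$ is a finite sum of maps factoring through morphisms $g_i\from a_i\to u$ of $U$. An element of $\langle A\rangle(u,u)$ fixing all the $g_i$ fixes this sum, so $B\to P$ is a Karoubi embedding.

Finally, $P$-modules vanishing on $B$ are the same as $U$-modules vanishing on $A$. So restriction along $U/A\to P/B$ is an equivalence of module categories, and the functor is a Morita equivalence.

(3) Call the pushout $P$. The functor $P\to U\otimes U'$ is injective on objects. By \eqref{eq:pushout}, applied to each leg, $U\otimes A'$ and $A\otimes U'$ are full subcategories of $P$, and
\begin{align*}
P((a,u'),(u,a'))&\cong\bigl(U(-,u)\otimes_AA(a,-)\bigr)\otimes\bigl(A'(-,a')\otimes_{A'}U'(u',-)\bigr)\\
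&\cong U(a,u)\otimes U'(u',a').
\end{align*}
The maps in the other direction are computed symmetrically. So $P\to U\otimes U'$ is a full embedding. A map $\sum g_i\otimes h_i\from(a,u'')\to(u,u')$ with $a\in A$ is fixed by $e\otimes\id_{u'}\in\langle P\rangle$, where $e\in\langle A\rangle$ fixes all the $g_i$. Maps with source in $U\otimes A'$ are treated in the same way.
\end{proof}

\begin{prop}\label{prop:excision}
For a Karoubi embedding $j\from A\to U$, there is a natural cofiber sequence $K(A)\to K(U)\to K(U/A)$. Consequently, $K$ preserves pushouts along Karoubi embeddings.
\end{prop}

\begin{proof}
The functor $\Perf(A)\to\Perf(U)$ is fully faithful. In the Verdier quotient, the mapping complex from $u$ to $u'$ is the cofiber of the composition map
\[
U(j-,u')\otimes^{\mathbf L}_AU(u,j-)\to U(u,u').
\]
Given finitely many $f_i\from a_i\to u'$, choose $\sum_lp_lq_l\in\langle A\rangle(u',u')$ fixing them, where each $p_lq_l$ factors through an object of $A$. Thus $f_i=\sum_lp_l(q_lf_i)$, and each $q_lf_i$ is a morphism of $A$.

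If $\sum_if_i\alpha_i=0$ for morphisms $\alpha_i$ of $A$, then $\sum_i(q_lf_i)\alpha_i=0$ for every $l$. This is the equational criterion for flatness, so $U(j-,u')$ is a flat $A$-module and the tensor product is underived. If $\sum_if_ig_i=0$ for maps $g_i\from u\to a_i$, then
\[
\sum_if_i\otimes g_i=\sum_lp_l\otimes q_l\sum_if_ig_i=0,
\]
so the composition map is injective. Its cofiber is therefore $(U/A)(u,u')$.

It follows that $\Perf(U)/\Perf(A)\to\Perf(U/A)$ is fully faithful and hits a set of generators, and \ref{K2} applies. The last claim follows from Proposition \ref{prop:kar}(2).
\end{proof}

Fix a free $k$-module $V$ of infinite rank and put $E=\End_k(V)$. Let $\Gamma$ be the full subcategory of $k$-modules on $k$ and $V$. The inclusion $k\to\Gamma$ is a Karoubi embedding, since each vector of $V$ is fixed by the projection onto finitely many basis vectors.

\begin{lem}\label{lem:swindle}
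We have $K(\Gamma\otimes C)\simeq0$ for every linear category $C$, and $K(E)\simeq0$.
\end{lem}

\begin{proof}
The functor $T=k^{(\NN)}\otimes-\from\Gamma\to\widehat\Gamma$ satisfies $T\cong\iota\oplus T$, where $\iota$ is the inclusion. The same holds after tensoring with $C$. By \ref{K1}, the identity of $K(\Gamma\otimes C)$ is null. The functor $E\to\Gamma$ is a Morita equivalence, so $K(E)\simeq0$ as well.
\end{proof}

\subsection{From linear categories to rings}

Let $\Cat_{k,*}=(\Cat_k)_{k/}$ be the category of linear categories with a chosen object. A superscript ``$\inj$'' indicates the wide subcategory of functors that are injective on objects.

\begin{prop}\label{prop:inj}
The inclusions $\Cat_k^{\inj}\to\Cat_k$ and $\Cat_{k,*}^{\inj}\to\Cat_{k,*}$ become equivalences after localizing at the $K$-equivalences.
\end{prop}

\begin{proof}
We use a theorem of Land--Nikolaus--Szumi\l o \cite[Theorem 1]{LNS17}. Suppose a cofibration category has a cylinder functor $\mathrm{Cyl}$ such that
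\[
\mathrm{Cyl}(X)\amalg_{X\amalg X}(Y\amalg Y)\to\mathrm{Cyl}(Y)
\]
is a cofibration for every cofibration $X\to Y$. Then its subcategory of cofibrations has the same localization at the weak equivalences.

Consider the canonical model structure on $\Cat_k$ (see \cite{DT14}) and the induced one on $\Cat_{k,*}$. The weak equivalences are the equivalences of categories, the cofibrations are the functors injective on objects, and all objects are cofibrant. Let $\mathrm{Cyl}(X)$ have the objects of $X\amalg X$, with morphisms pulled back from $X$ along the fold map. The displayed functor is then bijective on objects. So both inclusions become equivalences after inverting the equivalences of categories. Every $K$-equivalence factors as a $K$-equivalence that is injective on objects followed by an equivalence of categories, and the claim follows.
\end{proof}

\begin{constr}\label{con:ring}
For a linear category $A$, let $R_A=\bigoplus_{x,y}A(x,y)$ be the nonunital algebra whose product is composition, and is zero on non-composable pairs. Let $F=V\otimes V^*$, which is an ideal of $E$. Let $q\in F$ be the projection onto one basis vector. The semidirect product
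\[
S_A=E\oplus(F\otimes R_A)
\]
is a unital algebra, in which $E$ acts on the ideal $F\otimes R_A$ through $F$. The idempotents $p_x=q\otimes\id_x$ satisfy $p_yS_Ap_x=A(x,y)$. We define three linear categories:
\begin{itemize}
\item $A^+$ has objects $\Ob A\amalg\{\infty\}$, and its morphisms are the maps between the corresponding right $S_A$-modules $p_xS_A$ and $S_A$.
\item $A^\sharp$ has objects $\Ob A$, and its morphisms are the maps between the right $S_A$-modules $S_A\oplus p_xS_A$.
\item $A\times E$ has objects $\Ob A$ and morphisms $A(x,y)\times E$.
\end{itemize}
There is a functor $A\times E\to A^\sharp$ given by $(f,g)\mapsto g\oplus f$. All of this is functorial in $A\in\Cat_k^{\inj}$.
\end{constr}

\begin{lem}\label{lem:ring}
The functors $A\to A^+\leftarrow S_A$ are $K$-equivalences. For each object $a\in A$, so are the functors
\[
A\longleftarrow A\times E\longrightarrow A^\sharp\longleftarrow A^\sharp(a,a).
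\]
\end{lem}

\begin{proof}
The ideal of $S_A$ generated by the $p_x$ is $F\otimes R_A$. An element of $A^+(x,\infty)=S_Ap_x$ lies in this ideal. It is fixed by left multiplication by $\pi\otimes(\id_{y_1}+\dots+\id_{y_n})$, for suitable distinct objects $y_i$ and a suitable projection $\pi$ onto finitely many basis vectors. So $A\to A^+$ is a Karoubi embedding, with quotient Morita equivalent to $E$. It is a $K$-equivalence by Proposition \ref{prop:excision} and Lemma \ref{lem:swindle}.

The functors $S_A\to A^+$ and $A^\sharp(a,a)\to A^\sharp$ are Morita equivalences. Finally, the completion of $A\times E$ is $\widehat A\times\widehat E$, and $K(E)\simeq0$. On the factor $\widehat A$, the two functors out of $A\times E$ are the identity and the $K$-equivalence $x\mapsto p_xS_A$.
\end{proof}

\begin{cor}\label{cor:ring}
The inclusion induces an equivalence
\[
\Alg_k[\Keq^{-1}]\xrightarrow{\sim}\Cat_{k,*}[\Keq^{-1}].
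\]
\end{cor}

\begin{proof}
The second zigzag of Lemma \ref{lem:ring} is natural in $(A,a)\in\Cat^{\inj}_{k,*}$, and it lies in $\Alg_k$ when $A$ is an algebra. So $(A,a)\mapsto A^\sharp(a,a)$ is a homotopy inverse of $\Alg_k\to\Cat_{k,*}^{\inj}$. Now apply Proposition \ref{prop:inj}.
\end{proof}

\section{Main Result}\label{sec:main}

In this section, we prove Theorem \ref{thm:A}. We first construct geometric realizations of linear categories, and then use them to delocalize.

\subsection{Geometric realization}

We begin with an interval. Attaching the cone $\Gamma$ along a sum of two objects makes their classes opposite, and doing this twice makes two classes equal.

\begin{constr}
Let $e_0,e_m,e_1$ be the three coordinate summands of the ring $k\times k\times k$. Let $\Lambda$ be the full subcategory of modules over this ring on
\[
e_0,\quad e_m,\quad e_1,\quad e_0\oplus e_m,\quad e_m\oplus e_1.
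\]
The last two objects define a functor $k\amalg k\to\Lambda$, and we put
\[
I=\Lambda\amalg_{k\amalg k}(\Gamma\amalg\Gamma).
\]
The objects $e_0$ and $e_1$ are the \textbf{endpoints} of $I$. They define a functor $\partial I=k\amalg k\to I$.
\end{constr}

\begin{lem}\label{lem:interval}
The functor $\partial I\to I$ is a Karoubi embedding. For every linear category $C$, both endpoint inclusions $C\to I\otimes C$ are $K$-equivalences.
\end{lem}

\begin{proof}
The projections onto the summands $e_0$ and $e_1$ show that $\partial I\to\Lambda$ is a Karoubi embedding. So is $\Lambda\to I$, by Proposition \ref{prop:kar}(2). This gives the first claim.

By Proposition \ref{prop:excision} and Lemma \ref{lem:swindle}, $K(I\otimes C)$ is the cofiber of the map
\[
K(C)^2\to K(\Lambda\otimes C)\simeq K(C)^3
\]
whose matrix has columns $(1,1,0)$ and $(0,1,1)$. Adding either $(1,0,0)$ or $(0,0,1)$ as a third column gives a matrix that is invertible over $\ZZ$.
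\end{proof}

\begin{rem}\label{rem:noproj}
If $k\neq0$, no functor $I\to\widehat k$ sends $e_0$ to $k$. Indeed, the image of $V$ would be a finitely generated projective module containing $k^n$ as a summand for all $n$. So $I\otimes C$ is not a cylinder in the sense of model categories, and our comparisons will be zigzags.
\end{rem}

Let $\Del_{\inj}\subset\Del$ be the subcategory of injective maps. Recall that $\Del_{\inj}^{\op}\to\Del^{\op}$ is cofinal \cite[Lemma 6.5.3.7]{HTT}. In particular, $\Del_{\inj}$ is weakly contractible.

\begin{prop}\label{prop:simplices}
There is a functor $\DD^\bullet\from\Del_{\inj}\to\Cat_k$ with $\DD^0=k$ such that:
\begin{enumerate}
\item The functor $\partial\DD^n\to\DD^n$ is a Karoubi embedding, where $\partial\DD^n$ is the colimit of the $\DD^m$ over the proper faces $[m]\to[n]$.
\item For every injection $[m]\to[n]$ and every linear category $C$, the functor $\DD^m\otimes C\to\DD^n\otimes C$ is a $K$-equivalence.
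\end{enumerate}
\end{prop}

\begin{proof}
To an $r$-dimensional face $\sigma$ of the cube $[0,1]^{[n]}$, assign $I(\sigma)=I^{\otimes r}$, with one factor for each free coordinate. The endpoints make this a functor on the poset of nonempty faces. For a subcomplex $Z$ of the cube, put $I(Z)=\colim_{\sigma\subset Z}I(\sigma)$. Then
\[
I(Z\cup Z')=I(Z)\amalg_{I(Z\cap Z')}I(Z').
\]
The functor $I(\partial\sigma)\to I(\sigma)$ is an iterated pushout-product of $\partial I\to I$, or is $\emptyset\to k$ when $\sigma$ is a vertex. Adding one face at a time, Proposition \ref{prop:kar} shows that every inclusion of subcomplexes induces a Karoubi embedding.

Let $Z^n$ be the union of the facets $\{t_i=1\}$ for $i\in[n]$, and put $\DD^n=I(Z^n)$. An injection $[m]\to[n]$ embeds $Z^m$ into $Z^n$ by extending coordinates by zero. This makes $\DD^\bullet$ a functor, and $\DD^0=k$.

Each face of $Z^n$ lies in the image of a unique smallest $Z^m$, indexed by the coordinates that do not vanish identically on the face. Hence $\partial\DD^n=I(\partial Z^n)$, where $\partial Z^n\subset Z^n$ is the subcomplex on which some coordinate is zero. This proves (1).

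Call a nonempty subcomplex $Z$ \emph{acyclic} if every vertex of $Z$ induces a $K$-equivalence $C\to I(Z)\otimes C$ for all $C$. A single closed face is acyclic by Lemma \ref{lem:interval}. If $Z$, $Z'$ and $Z\cap Z'$ are acyclic, then so is $Z\cup Z'$, by Proposition \ref{prop:excision}. By induction on $r\geq1$, any union of $r$ closed faces containing the vertex $(1,\dots,1)$ is acyclic: the last face meets the union of the others in a union of $r-1$ such faces. In particular every $Z^n$ is acyclic, and (2) follows by the two-out-of-three property.
\end{proof}

\begin{defn}
The \textbf{geometric realization} of a functor $B\from\Del_{\inj}^{\op}\to\Cat_k$ is the ordinary coend
\[
\|B\|=\int^{[n]\in\Del_{\inj}}\DD^n\otimes B_n\in\Cat_k.
\]
It receives a natural functor from $B_0$.
\end{defn}

\begin{prop}\label{prop:realization}
Let $\nu\from\Cat_k\to\cN$ be a functor to a cocomplete $\infty$-category. Suppose that $\nu$ inverts $K$-equivalences, and that it preserves coproducts, sequential colimits, and pushouts along Karoubi embeddings. Then there is an equivalence
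\[
\colim_{[n]\in\Del_{\inj}^{\op}}\nu(B_n)\simeq\nu\|B\|,
\]
natural in $B$ and compatible with the maps from $\nu(B_0)$.
\end{prop}

\begin{proof}
Let $\Theta(B)=\int^{[n]}\nu(\DD^n\otimes B_n)$ be the coend in $\cN$. Both coends are colimits over the same twisted arrow category, so there is a natural map $\theta_B\from\Theta(B)\to\nu\|B\|$.

The functor $\Del_{\inj}\to\Fun(\Cat_k,\cN)$, $[m]\mapsto\nu(\DD^m\otimes-)$, inverts every morphism by Proposition \ref{prop:simplices}(2). As $\Del_{\inj}$ is weakly contractible, this functor is equivalent to the constant one at its value $\nu$ on $[0]$. Hence $\Theta(B)\simeq\colim_n\nu(B_n)$, naturally in $B$ and under $\nu(B_0)$. It remains to show that $\theta_B$ is an equivalence.

For a semisimplicial set $X$ and a linear category $C$, write $X\cdot C$ for the object $[m]\mapsto\coprod_{X_m}C$. If $B=\Delta^n\cdot C$ with $\Delta^n$ representable, then both sides of $\theta_B$ are $\nu(\DD^n\otimes C)$ by the co-Yoneda lemma.

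In general, let $\sk_nB$ agree with $B$ in degrees $\leq n$ and be empty in higher degrees. There is a pushout square
\[
\begin{tikzcd}
\partial\Delta^n\cdot B_n\ar[r]\ar[d]&\Delta^n\cdot B_n\ar[d]\\
\sk_{n-1}B\ar[r]&\sk_nB.
\end{tikzcd}
\]
In each degree, two parallel arrows of this square are isomorphisms. So $\Theta$ carries it to a pushout. The functor $\|-\|$ carries it to a pushout along the Karoubi embedding $\partial\DD^n\otimes B_n\to\DD^n\otimes B_n$, so $\nu\|-\|$ also carries it to a pushout.

The two objects on the left are empty in degrees $\geq n$. By induction on $n$, starting from the empty object, $\theta$ is therefore an equivalence on all objects that are empty above degree $n$. Finally, both $\Theta$ and $\nu\|-\|$ preserve the colimit $B=\colim_n\sk_nB$.
\end{proof}

\subsection{Delocalization}

Let $\cG\subset\Cat_k$ be a small skeleton of the finitely presentable objects, containing $k$. Let $\cP(\cG)$ be the $\infty$-category of presheaves of spaces on $\cG$, with Yoneda embedding $y$. Let
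\[
L\from\cP(\cG)\to\Mod_{K(k)}
\]
be the colimit-preserving extension of $K|_{\cG}$.

The maps inverted by $L$ form a strongly saturated class of small generation \cite[Proposition 5.5.4.16]{HTT}. So there is an accessible reflective localization $\ell\from\cP(\cG)\to\cN$ inverting exactly these maps. The induced functor $\overline L\from\cN\to\Mod_{K(k)}$ is conservative and preserves colimits.

The $\infty$-category $\cN$ is presented by a left Bousfield localization of the projective model structure on the ordinary category $\sPre(\cG)$ of simplicial presheaves \cite[\S A.3.7]{HTT}. We also write $\ell$ for the localization functor $\sPre(\cG)\to\cN$.

For $A\in\Cat_k$, let $NA$ be the presheaf of sets $G\mapsto\Hom(G,A)$, and put
\[
\nu=\ell\circ N\from\Cat_k\to\cN.
\]
The category $\cG_{/A}$ is filtered with colimit $A$, so \ref{K1} gives $\overline L\nu\simeq K$. Since $\overline L$ is conservative and preserves colimits, $\nu$ inverts precisely the $K$-equivalences, and it preserves every colimit that $K$ preserves. In particular, Proposition \ref{prop:realization} applies to $\nu$.

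\begin{thm}[Delocalization]\label{thm:deloc}
The functor $\nu$ induces equivalences
\[
\Cat_k[\Keq^{-1}]\xrightarrow{\sim}\cN\qquad\text{and}\qquad\Cat_{k,*}[\Keq^{-1}]\xrightarrow{\sim}\cN_{\nu(k)/}.
\]
\end{thm}

\begin{proof}
As in the proof of the main theorem of \cite{ACP25}, we construct a functor $\Phi$ in the opposite direction, between ordinary categories, and compare both composites with the identity.

For $X\in\sPre(\cG)$, define a simplicial linear category $B(X)$ and a simplicial presheaf $Q(X)$ by
\[
B_n(X)=\coprod_{\substack{G_0\to\dots\to G_n\\x\in X_n(G_n)}}G_0,
\qquad
Q_n(X)=\coprod_{\substack{G_0\to\dots\to G_n\\x\in X_n(G_n)}}y(G_0).
\]
The coproducts run over the $n$-simplices of the nerve of the category of elements of $X_n$. The simplicial structure is the diagonal of the evident bisimplicial one. We put
\[
\Phi(X)=\|B(X)\|\in\Cat_k.
\]

The canonical map $Q(X)\to X$ is an objectwise weak equivalence \cite[\S2]{Dug01}. Indeed, for fixed $G$ and $q$, the category of pairs $(G\to G',\,x\in X_q(G'))$ is a disjoint union, indexed by $X_q(G)$, of categories with initial objects. There is also a natural map $Q_n(X)\to N(B_n(X))$. It is inverted by $L$, because $K$ preserves coproducts. Using Proposition \ref{prop:realization}, we obtain natural equivalences
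\begin{equation}\label{eq:section}
\ell(X)\simeq\colim_{\Del^{\op}}\ell(Q_n(X))\simeq\colim_{\Del^{\op}}\nu(B_n(X))\simeq\nu\Phi(X).
\end{equation}
In particular, $\Phi$ carries the maps inverted by $\ell$ to $K$-equivalences. It therefore induces a functor $\cN\to\Cat_k[\Keq^{-1}]$, which is right inverse to $\nu$.

Now let $A\in\Cat_k$. A summand of $B_n(NA)$ is indexed by a chain $G_0\to\dots\to G_n\to A$, so it comes with a functor to $A$. This gives a map from $B(NA)$ to the constant object $\const A$, and hence a natural zigzag
\begin{equation}\label{eq:zigzag}
\Phi(NA)\longrightarrow\|\const A\|\longleftarrow A.
\end{equation}
The composite $Q(NA)\to N(B(NA))\to NA$ is the canonical weak equivalence. So the first arrow is a $K$-equivalence, by Proposition \ref{prop:realization}. The second arrow is a $K$-equivalence by the same proposition and the weak contractibility of $\Del_{\inj}$. Thus $\Phi$ is also left inverse to $\nu$, which proves the first claim.

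For the second claim, note that $y(k)=Nk$ is projectively cofibrant. Hence $\cN_{\nu(k)/}$ is the localization of $\sPre(\cG)_{y(k)/}$ at the maps inverted by $\ell$, by the dual of \cite[Corollary 7.6.13]{Cis19}.

A point $x\in X_0(k)$ selects a summand $k$ of $B_0(X)$, and thus an object of $\Phi(X)$. So $\Phi$ lifts to a functor $\sPre(\cG)_{y(k)/}\to\Cat_{k,*}$. The zigzag \eqref{eq:zigzag} preserves the chosen objects, so this lift is left inverse to $\nu$ after localization. Taking $A=k$ in \eqref{eq:zigzag} also shows that $k\to\Phi(y(k))$ is a $K$-equivalence.

The chosen object of $\Phi(X)$ is the composite $k\to\Phi(y(k))\to\Phi(X)$. By the naturality of \eqref{eq:section}, the endofunctor of $\cN_{\nu(k)/}$ induced by $\nu\Phi$ is therefore precomposition with an automorphism of $\nu(k)$. This is an equivalence, which finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

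Write $\gamma\from\Cat_k\to\cM=\Cat_k[\Keq^{-1}]$ for the localization functor. Put $\one=\gamma(k)$, and let $\Kb\from\cM\to\Mod_{K(k)}$ be the functor induced by $K$. The proof rests on three properties.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $\cM$ is presentable, and $\Kb$ is conservative and preserves colimits.
\item\label{M2} $\cM$ is additive, and $\Kb$ induces an equivalence $\Map_{\cM}(\one,X)\xrightarrow{\sim}\Omega^\infty\Kb X$ for all $X\in\cM$.
\item\label{M3} If $k$ is regular noetherian, then $\cM$ is stable.
\end{enumerate}

Property \ref{M1} follows from Theorem \ref{thm:deloc}. We prove the other two afterwards, in Propositions \ref{prop:M2} and \ref{prop:M3}.

\begin{thm}\label{thm:main}
If $k$ is regular noetherian, then $K$-theory induces equivalences
\[
\Cat_k[\Keq^{-1}]\xrightarrow{\sim}\Mod_{K(k)}
\qquad\text{and}\qquad
\Alg_k[\Keq^{-1}]\xrightarrow{\sim}(\Mod_{K(k)})_{K(k)/}.
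\]
\end{thm}

\begin{proof}
Consider the objects $X\in\cM$ such that $\Map(X,Y)\to\Map(\Kb X,\Kb Y)$ is an equivalence for all $Y$. By \ref{M2} and \ref{M3}, they include $\Sigma^n\one$ for all $n\in\ZZ$. By \ref{M1}, they are closed under colimits.

If $\Map(\Sigma^n\one,Y)$ is contractible for all $n$, then $\Kb Y\simeq0$, and so $Y\simeq0$. Hence the objects $\Sigma^n\one$ generate $\cM$ under colimits, and $\Kb$ is fully faithful. Its essential image contains $K(k)$ and is closed under shifts and colimits, so $\Kb$ is an equivalence.

The second equivalence follows from the first, Corollary \ref{cor:ring}, and the pointed half of Theorem \ref{thm:deloc}.
\end{proof}

\begin{prop}[Property \ref{M2}]\label{prop:M2}
The $\infty$-category $\cM$ is additive, and the natural map $\Map_{\cM}(\one,-)\to\Omega^\infty\Kb$ is an equivalence.
\end{prop}

\begin{proof}
Let $\Add$ be the $(2,1)$-category of small idempotent complete additive linear categories. The functor $A\mapsto\widehat A$ exhibits $\Add$ as the localization of $\Cat_k$ at the Morita equivalences; compare \cite{DT14}. So $\cM$ is also the localization of $\Add$ at the $K$-equivalences, and we write $\gamma\from\Add\to\cM$ for this functor too.

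In $\Add$, finite products are also coproducts, and $K$-equivalences are closed under them. The adjunctions defining finite products and coproducts therefore descend to the localization \cite[Propositions 7.1.13 and 7.1.14]{Cis19}. So $\cM$ is semiadditive and $\gamma$ preserves direct sums. The shear map $A\times A\to A\times A$ is a $K$-equivalence by \ref{K1}, so $\cM$ is additive.

A finite-product-preserving functor from a semiadditive $\infty$-category to spaces lifts uniquely to $\mathbb E_\infty$-monoids, as do natural transformations between such functors. The values are grouplike if the source is additive \cite[\S2]{GGN15}. Let $T$ be such a functor on $\cM$. Then
\[
\Map(\Omega^\infty\Kb,T)\simeq\Map(\Omega^\infty K,T\gamma)\simeq\Map\bigl((-)^{\simeq},T\gamma\bigr)\simeq T(\one).
\]
The first equivalence is the universal property of $\gamma$. The second follows from \ref{K3}, since $T\gamma$ is grouplike. The third is the Yoneda lemma, since $\widehat k$ corepresents $A\mapsto A^\simeq$ on $\Add$.

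The composite is evaluation at $[k]\in\Omega^\infty K(k)$, which is the class that classifies the map $\Map_{\cM}(\one,-)\to\Omega^\infty\Kb$. This map is therefore an equivalence, by the Yoneda lemma in the $\infty$-category of finite-product-preserving functors.
\end{proof}

It remains to desuspend. Free algebras do this correctly in negative degrees, where excision holds. We correct the remaining degrees by attaching cells, which \ref{M1} and \ref{M2} allow us to do functorially.

\begin{prop}[Property \ref{M3}]\label{prop:M3}
If $k$ is regular noetherian, then $\cM$ is stable.
\end{prop}

\begin{proof}
\emph{Step 1: nonnegative degrees.} Let $\cM'\subset\cM$ be the full subcategory generated by $\one$ under colimits. Its inclusion has a right adjoint $c$. For $X\in\cM$, the module $\Kb(cX)$ is connective by \ref{K5} and \ref{M1}. The counit $cX\to X$ is an equivalence on $\Map(\one,-)$. So \ref{M2} shows that
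\begin{equation}\label{eq:cover}
\Kb(cX)\to\Kb X\text{ is a connective cover.}
\end{equation}
Also by \ref{M2}, the comparison map
\begin{equation}\label{eq:loop}
\Kb(\Omega X)\to\Omega\Kb X
\end{equation}
is an isomorphism on $\pi_n$ for $n\geq0$. Here $\Omega X$ is the loop object in $\cM$.

\emph{Step 2: negative degrees.} Let $S$ be an algebra, and let $k\langle S\rangle$ be the free algebra on its underlying set. Sending the generator $s$ to $(0,s)$ defines a surjection $k\langle S\rangle\to k\times S$. Form the pullback of algebras
\[
\begin{tikzcd}
P_S\ar[r]\ar[d]&k\langle S\rangle\ar[d,two heads]\\
k\ar[r]&k\times S,
\end{tikzcd}
\]
which is functorial in $S$. For an algebra $R$, let $\widetilde\gamma(R)$ be the cofiber of the unit map $\one\to\gamma(R)$.

We have $\widetilde\gamma(k)\simeq0$, and $\widetilde\gamma(k\langle S\rangle)\simeq0$ by \ref{K5}. Moreover $\gamma(k\times S)\simeq\one\oplus\gamma(S)$, and the first component of the unit map is the identity. So the inclusion of the second summand gives a natural equivalence $\gamma(S)\simeq\widetilde\gamma(k\times S)$.

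Put $Y_S=\widetilde\gamma(P_S)$. Applying $\widetilde\gamma$ to the square, we get a natural map
\[
Y_S\to\Omega\gamma(S).
\]
The fiber of the composite $\Kb Y_S\to\Kb\Omega\gamma(S)\to\Omega K(S)$ is the total fiber of the square of $K$-theory spectra. It is connective by \ref{K4}. So this composite is an isomorphism on $\pi_n$ for $n<0$.

\emph{Step 3: gluing.} Define $D(S)$ by the pushout
\[
\begin{tikzcd}
cY_S\ar[r]\ar[d]&c\,\Omega\gamma(S)\ar[d]\\
Y_S\ar[r]&D(S).
\end{tikzcd}
\]
It has a natural map to $\Omega\gamma(S)$. By \eqref{eq:cover}, there is a cofiber sequence
\[
\tau_{\geq0}\Kb\Omega\gamma(S)\to\Kb D(S)\to\tau_{<0}\Kb Y_S.
\]
Hence $\Kb D(S)\to\Omega K(S)$ is an isomorphism on $\pi_n$ for $n\geq0$ by \eqref{eq:loop}, and for $n<0$ by Step 2. It follows that $\Kb$ inverts the adjoint map $\Sigma D(S)\to\gamma(S)$. By \ref{M1}, this map is an equivalence.

\emph{Step 4: conclusion.} By Step 3 and Lemma \ref{lem:ring}, the functor $A\mapsto D(S_A)$ from $\Cat_k^{\inj}$ to $\cM$ comes with a natural equivalence $\Sigma D(S_A)\simeq\gamma(A)$. The functor $\Sigma$ is conservative by \ref{M1}, so $A\mapsto D(S_A)$ inverts $K$-equivalences. By Proposition \ref{prop:inj}, it descends to a functor $\overline D\from\cM\to\cM$ with $\Sigma\overline D\simeq\id$.

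Now $\Kb\,\overline D\simeq\Sigma^{-1}\Kb$ preserves colimits, and hence so does $\overline D$, by \ref{M1}. Therefore $\overline D\Sigma\simeq\Sigma\overline D\simeq\id$. So the suspension functor of the pointed $\infty$-category $\cM$ is an equivalence, and $\cM$ is stable \cite[Corollary 1.4.2.27]{HA}.
\end{proof}

\begin{rem}
Regularity is used only through \ref{K5}, in Proposition \ref{prop:M3}. Theorem \ref{thm:deloc} and Proposition \ref{prop:M2} hold for all $k$. We do not know whether Theorem \ref{thm:main} holds over a singular base.
\end{rem}

\section{Application: the realization problem}\label{sec:appl}

We now return to the question from the introduction.

\begin{problem}
Which spectra are the $K$-theory of a ring? Which sequences of abelian groups are the $K$-groups of a ring?
\end{problem}

We also control the ring. Following \cite{AGP02}, a nonzero ring is \textbf{purely infinite simple} if it is not a division ring and, for each $r\neq0$, there are elements $a,b$ with $arb=1$.

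\begin{thm}\label{thm:real}
Let $k$ be a regular noetherian commutative ring, $M$ a $K(k)$-module, and $m\in\pi_0M$.
\begin{enumerate}
\item There are a $k$-algebra $R$ and an equivalence of $K(k)$-modules $K(R)\simeq M$ carrying $[R]$ to $m$.
\item If $k$ is a field, then $R$ can be chosen purely infinite simple.
\item If $k$ and all the groups $\pi_nM$ are countable, then in both (1) and (2) the algebra $R$ can be chosen countable.
\end{enumerate}
\end{thm}

Part (2) needs one more ingredient, which we prove after the theorem and its corollaries.

\begin{prop}\label{prop:simple}
Every algebra over a field is $K$-equivalent, through unital algebra maps, to a purely infinite simple algebra.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:real}]
A localization functor is essentially surjective, so (1) follows from Theorem \ref{thm:main}. Part (2) then follows from Proposition \ref{prop:simple}.

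For (3), let $R$ be as in (1) or (2). It is the filtered union of its countable subalgebras, and a countable ring has countable $K$-groups. By \ref{K1}, we can choose countable subalgebras $R_0\subset R_1\subset\cdots$ such that $K_*(R_0)\to K_*(R)$ is surjective and the kernel of $K_*(R_i)\to K_*(R)$ maps to zero in $K_*(R_{i+1})$. The inclusion of $\bigcup_iR_i$ into $R$ is then a $K$-equivalence.

In case (2), we also put into $R_0$ a nonzero element that is not invertible in $R$. For each nonzero $r\in R_i$, we put into $R_{i+1}$ elements $a,b$ with $arb=1$. The union is then purely infinite simple.
\end{proof}

\begin{cor}\label{cor:real}\leavevmode
\begin{enumerate}
\item A spectrum is the $K$-theory of a ring if and only if it admits a $K(\ZZ)$-module structure.
\item For every field $k$ and every sequence $(A_n)_{n\in\ZZ}$ of abelian groups, there is a purely infinite simple $k$-algebra $R$ with $K_n(R)\cong A_n$ for all $n\in\ZZ$.
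\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $k=\ZZ$ in Theorem \ref{thm:real}. For (2), the truncation $K(k)\to\tau_{\leq0}K(k)=H\ZZ$ is a map of $\mathbb E_\infty$-rings. It makes $\bigoplus_n\Sigma^nHA_n$ a $K(k)$-module, to which Theorem \ref{thm:real} applies.
\end{proof}

For example, for every abelian group $A$ and every $n\geq1$, there is a ring $R$ such that $B\mathrm{GL}(R)^+$ is the Eilenberg--Mac Lane space $K(A,n)$. Part (1) also shows that every scheme and every small dg category has the same $K$-theory spectrum as some ordinary ring.

Since the delocalization $\Phi$ is a functor between ordinary categories, it realizes diagrams as well.

\begin{cor}
Let $k$ be regular noetherian and let $J$ be a small ordinary category. Every functor $J\to\Mod_{K(k)}$ is the $K$-theory of a strictly commutative diagram $J\to\Cat_k$. Moreover, every homotopy coherent action of a discrete group on a $K(k)$-module comes from an action on a $k$-algebra by automorphisms.
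\end{cor}

\begin{proof}
By Theorems \ref{thm:deloc} and \ref{thm:main}, we may regard the functor as taking values in $\cN\subset\cP(\cG)$. It can be rectified to a strict diagram $J\to\sPre(\cG)$ \cite[Proposition 4.2.4.4]{HTT}. Its composite with $\Phi$ has the required $K$-theory, by \eqref{eq:section}. If $J$ is a group, this composite lands in $\Cat_k^{\inj}$, and we can compose further with $A\mapsto S_A$ and use Lemma \ref{lem:ring}.
\end{proof}

We finish with the postponed proof. It borrows a device familiar from $C^*$-algebras, namely adding a faithful representation that is invisible to $K$-theory.

\begin{proof}[Proof of Proposition \ref{prop:simple}]
Let $R$ be an algebra over a field $k$. Replacing $R$ by $R\times E$, we may assume that $R\neq0$. We construct a $K$-equivalence $\varphi\from R\to R'$ such that $R'$ has a nontrivial idempotent and such that, for each $r\neq0$, there are $a',b'\in R'$ with $a'\varphi(r)b'=1$.

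Let $\lambda$ be an infinite cardinal with $\lambda\geq\dim_kR$. Apply Construction \ref{con:ring} to $R$, taking for $V$ the direct sum of $\lambda$ copies of $R$. Left multiplication defines an algebra map $\pi\from R\to E=\End_k(V)$. For $r\neq0$, the operator $\pi(r)$ has rank $\lambda=\dim V$, so there are $a,b\in E$ with $a\pi(r)b=1$.

Write $S=S_R$, and let $p\in S$ be the idempotent attached to the unique object of $R$. Put $R'=R^\sharp=\End_S(S\oplus pS)$, and let $\varphi$ be the composite
\[
R\xrightarrow{(\id,\pi)}R\times E\longrightarrow R'.
\]
The first map is a section of the $K$-equivalence $R\times E\to R$. So $\varphi$ is a $K$-equivalence, by Lemma \ref{lem:ring}. The projection onto the summand $S$ is a nontrivial idempotent of $R'$.

Since $E\oplus E\cong E$ as right $E$-modules, we have $S\oplus S\cong S$. Hence there are $S$-linear maps $i\from S\oplus pS\to S$ and $s\from S\to S\oplus pS$ with $si=\id$. As $\varphi(r)=\pi(r)\oplus r$, we get
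\[
(s\circ a\circ\mathrm{pr}_1)\,\varphi(r)\,(\mathrm{in}_1\circ b\circ i)=1,
\]
as required. In particular, $\varphi$ is injective.

Iterating gives a sequence of injective $K$-equivalences $R\to R'\to R''\to\cdots$. Its colimit is purely infinite simple, and is $K$-equivalent to $R$ by \ref{K1}.
\end{proof}

\end{document}
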